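\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.55cm]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{First-order convergence of minimizing movements through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Almgren--Taylor--Wang scheme with time step $h$, started from any smooth bounded set in any dimension, approximates the level set mean curvature flow with error at most $h|\log h|^{34}$ for all times. Nothing is assumed about the singularities, about fattening, or about the choice of minimizers. For a ball the error is at least of order $h|\log h|$, so the rate is optimal up to the power of the logarithm. As a consequence, the energy convergence hypothesis of Luckhaus--Sturzenhecker holds, with an explicit rate, for almost every set parallel to the initial one.
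\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The accuracy of minimizing movements}
Let $d_F$ be the signed distance from the boundary of a set $F\subset\R^{n+1}$, negative inside $F$. The scheme of Almgren--Taylor--Wang and Luckhaus--Sturzenhecker \cite{ATW,LS} approximates mean curvature flow by choosing, for a time step $h>0$,
\begin{equation}\label{scheme}
E^h_k\in\operatorname*{argmin}_E\Big\{P(E)+\frac1h\int_E d_{E^h_{k-1}}\,dx\Big\},\qquad k\ge1 .
\end{equation}
The empty set is followed by the empty set. We call $E^h_t:=E^h_{[t/h]}$ a \emph{discrete flow}. Its $L^1$-limits as $h\to0$ are the \emph{flat flows}.

A good deal is known about these limits. They are trapped by the level set flow of \cite{ES1,CGG}, by work of Chambolle \cite{Cha}. Luckhaus and Sturzenhecker \cite{LS} showed that they are BV solutions provided that
\begin{equation}\label{energy}
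\int_0^TP(E^h_t)\,dt\longrightarrow\int_0^TP(E_t)\,dt ,
\end{equation}
and De Philippis and Laux \cite{DPL} verified \eqref{energy} for mean convex data. Recently De Gennaro and Stuvard \cite{DGS} proved, for $n\le6$ and without \eqref{energy}, that every flat flow is carried by an integral Brakke flow, which may have more mass than the perimeter.

These results rest on compactness, and do not tell how far the discrete flow with a given $h$ is from the true one. While the flow is smooth, time discretizations of this kind have error $O(h)$; see for instance Ishii \cite{Ish} for thresholding. But the purpose of \eqref{scheme} is to go beyond singularities. In that regime, algebraic rates of low order are known for other approximations of the level set equation \cite{Dec,Mit}, and we know of no published rate for \eqref{scheme}.

One might expect an error no better than $\sqrt h$. The scheme does not resolve features smaller than $\sqrt h$, the flow does create such features, and in high dimension neither their shape nor their multiplicity is understood. The exponent $1/2$ is also the threshold for \eqref{energy}. Indeed, each iterate satisfies $P(E^h_k)\le P(G)+Ch^{-1/2}|E^h_k\triangle G|$ for every set $G$, so an $L^1$ error of size $o(\sqrt h)$ rules out any loss of perimeter.

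\subsection{The main result}
We show that singularities cost only logarithmic factors. Let $n\ge1$ and let $E_0\subset\R^{n+1}$ be a bounded open set with $C^\infty$ boundary. Fix $s_0\in(0,1/8)$ such that $d_{E_0}$ is smooth on $\{|d_{E_0}|<8s_0\}$, and set $E_0(s):=\{d_{E_0}<s\}$. Let $u$ be the viscosity solution of
\[
\partial_tu=|Du|\diver\frac{Du}{|Du|},\qquad u(\cdot,0)=\max\{-1,\min\{d_{E_0},1\}\} .
\]

\begin{theorem}\label{thm:main}
There is $h_0=h_0(E_0,s_0)>0$ with the following property. Let $0<h<h_0$ and $|s|\le s_0$, and set $\eps_h:=h|\log h|^{34}$. Then every discrete flow starting from $E_0(s)$ satisfies
\begin{equation}\label{main}
\{u(\cdot,t)<s-\eps_h\}\subset E^h_t\subset\{u(\cdot,t)\le s+\eps_h\}\qquad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

Thus discretizing time perturbs the evolution less than moving the initial boundary by $\eps_h$. This statement remains meaningful when the flow fattens. For a ball, \eqref{main} is false with $ch|\log h|$ in place of $\eps_h$ (Remark~\ref{rmk:ball}). The exponent $34$ comes from generous choices in the proof, and we do not determine the best power of the logarithm.

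To pass to volumes and perimeters, set
\[
\mathfrak m(s,\eps):=\int_0^\infty\big|\{|u(\cdot,t)-s|\le\eps\}\big|\,dt .
\]

\begin{corollary}\label{cor:energy}
Let $|s|\le s_0$ and $E_t:=\{u(\cdot,t)<s\}$. Suppose that $\mathfrak m(s,\eps)=O(\eps^\alpha)$ as $\eps\to0$, for some $\alpha\in(\frac12,1]$. Then, for small $h$, all discrete flows starting from $E_0(s)$ satisfy
\begin{equation}\label{rates}
\int_0^\infty|E^h_t\triangle E_t|\,dt\le C\eps_h^\alpha,\qquad
\int_0^\infty\big|P(E^h_t)-P(E_t)\big|\,dt\le C\,\frac{\eps_h^\alpha}{\sqrt h},
\end{equation}
with $C$ independent of $h$. In particular \eqref{energy} holds. The assumption is satisfied
\begin{itemize}
\item[(i)] with $\alpha=1$, for almost every $s$;
\item[(ii)] with some $\alpha>\frac12$, for every $s$ outside a set of Hausdorff dimension at most $\frac12$;
\item[(iii)] with $\alpha=1$ and $s=0$, if $\partial E_0$ has positive mean curvature.
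\end{itemize}
\end{corollary}

In these cases, when $n\le6$, the Brakke flow of \cite{DGS} is the unit density boundary of $E_t$ for a.e.\ $t$, and the conditional theorem of \cite{LS} applies. Item (i) is a discrete and quantitative counterpart of the results on almost every level set in \cite{ES4,UL}. Item (iii) adds a rate to \cite{DPL}. We do not claim \eqref{energy} for every $s$.

\subsection{Strategy of the proof}
Let $M_t$ be a smooth mean curvature flow with second fundamental form $A$, and let $\Box=\partial_t-\Delta_{M_t}$. The distance $D$ from $M_t$ to a nearby flow satisfies, to leading order, $\Box\log D\ge|A|^2$. Inequalities of this type go back to \cite{Son}, and they play a central role in \cite{BK}. If the second flow is a discrete one, an error of size $h(\Delta H+|A|^2H)/D$ appears. We show that $D$ nevertheless stays above roughly $h$ times the curvature. There are three ingredients.

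The first removes the singularities. As in \cite{ES1}, we replace the level set flow by a steep smooth graph in one more dimension. A slope which is a negative power of $h$ is enough. Then, along the graph, $|A|^2$ is dominated by $\Box\xi$ for a function $\xi$ of size $|\log h|$. Hence errors which are quadratic in the curvature can be absorbed at logarithmic cost.

The second is a linear noncollapsing estimate. We show that the solution of $\Box R=-|A|^2R$ is a lower bound for the radii of the balls touching $M_t$ on the two sides. This comes from the two-point computation of Andrews and Brendle \cite{And,Bre}, by adding the interior and exterior inequalities. No mean convexity is needed. The barrier for $D$ is essentially $h/(R+\sqrt h)$.

The third deals with the term $h\Delta H$, the truncation error of the implicit Euler method. It is linear in the curvature, so it is not dominated pointwise by the quadratic gain, for instance on two almost flat sheets close to each other. It is, however, a divergence. We therefore estimate the ratio between the barrier and $D$ in $L^p$, in the spirit of Huisken's integral estimates \cite{Hui}, with $p$ a power of $|\log h|$. Since the geometry is polynomially bounded, this gives a pointwise bound directly. Where the graph is not resolved by the scheme, we mollify the distance in the ambient space instead, and use the numerical dissipation of the implicit step.

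No smoothness of the minimizers is used, which is why there is no restriction on $n$.

Section~\ref{sec:prelim} collects estimates for the scheme and for the graphs. Section~\ref{sec:avoid} proves that a discrete flow avoids a graphical flow. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and its consequences.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{One step of the scheme}
We use the scheme in $\R^m$ for $m=n+1$ and $m=n+2$. Minimizers are identified with their sets of points of density one. The following facts are essentially classical \cite{ATW,LS}. Item (d) also follows from the calibration in \cite{DGS}.

\begin{lemma}\label{lem:step}
Let $F\subset\R^m$ be bounded, open and nonempty, and let $E$ minimize $P(E)+h^{-1}\int_Ed_F$. There is $C=C(m)$ such that the following hold.
\begin{itemize}
\item[(a)] If $\varrho\ge C\sqrt h$ and $B_\varrho(x)$ is disjoint from $F$ (respectively, contained in $F$), then $B_{\varrho-Ch/\varrho}(x)$ is disjoint from $E$ (respectively, contained in $E$). In particular, $d_F\le C\sqrt h$ on $\overline E$ and $d_F\ge-C\sqrt h$ outside $E$.
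\item[(b)] $E$ is open. For $\varrho\le\sqrt h/C$ one has $|E\cap B_\varrho(x)|\ge\varrho^m/C$ if $x\in\overline E$, and $|B_\varrho(x)\setminus E|\ge\varrho^m/C$ if $x\notin E$.
\item[(c)] Let $x\in\overline E$ and $\phi\in C^2$, with $\phi\le0$ on $\overline E$ near $x$, $\phi(x)=0$ and $D\phi(x)\neq0$. Then $\diver(D\phi/|D\phi|)(x)\le-d_F(x)/h$.
\item[(d)] $P(E)\le P(G)+Ch^{-1/2}|E\triangle G|$ for every set $G$ of finite perimeter.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $B=B_{\varrho'}(x)$. The divergence theorem for the field $(\cdot-x)/\varrho'$ on $E\cap B$ gives, for a.e.\ $\varrho'$, the bound $P(E\setminus B)\le P(E)+\frac m{\varrho'}|E\cap B|$. In the first case $d_F\ge\varrho-\varrho'$ on $B$. So minimality forces $|E\cap B|=0$ as soon as $(\varrho-\varrho')/h>m/\varrho'$. The second case is symmetric.

(b) By (a), $|d_F|\le C\sqrt h$ on every ball of radius $\sqrt h$ which meets $\partial E$. Hence $E$ is a $(C/\sqrt h,\sqrt h)$-minimizer of the perimeter, and \cite[Theorem 21.11]{Mag} applies.

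(c) Subtracting $|\cdot-x|^4$, we may assume that the contact is strict. For small $\eps>0$, the part $U$ of $E\cap\{\phi>-\eps\}$ near $x$ has positive measure, and it shrinks to $x$ as $\eps\to0$. For a.e.\ $\eps$, the divergence theorem and minimality give
\[
\int_U\diver\frac{D\phi}{|D\phi|}\le P(E)-P(E\setminus U)\le-\frac1h\int_Ud_F .
\]

(d) For a.e.\ $x$, the ball $B=B_{\sqrt h}(x)$ satisfies
\[
P(E;B)\le P(G;B)+\HH^{m-1}\big((E\triangle G)\cap\partial B\big)+Ch^{-1/2}|(E\triangle G)\cap B| .
\]
This is trivial if $B$ misses $\partial E$. Otherwise it follows by comparison with $(G\cap B)\cup(E\setminus B)$. Now integrate in $x$.
\end{proof}

For a discrete flow in $\R^{n+1}$ set $\varrho_k:=\sup\{|x|:x\in E^h_k\}$. Applying (c) at a farthest point we get $\varrho_{k-1}\ge\varrho_k+nh/\varrho_k$. Therefore, as long as $E^h_k\ne\emptyset$,
\begin{equation}\label{radius}
\varrho_{k-1}^2\ge\varrho_k^2+2nh+n^2h^2/\varrho_k^2 .
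\end{equation}
So we can fix $T$ such that all discrete flows from $E_0(s)$, $|s|\le4s_0$, $h\le1$, and all the sets $\{u(\cdot,t)\le4s_0\}$, are empty for $t\ge T-1$.

We also use the qualitative convergence of the scheme to the level set flow \cite{Cha,CMP}, in the following form.

\begin{theorem}\label{thm:qual}
Let $h_j\to0$ and $s_j\to s\in[-2s_0,2s_0]$, and let $E^{h_j}_t$ be discrete flows from $E_0(s_j)$. If $u(x,t)<s$, then $x\in E^{h_j}_t$ for large $j$. If $u(x,t)>s$, then $x\notin E^{h_j}_t$ for large $j$.
\end{theorem}

\subsection{The distance to a discrete flow}
From now on $N:=n+1$. Take a discrete flow in $\R^{N+1}$ starting from a bounded open set, and a cubic lattice in $\R^N\times\{0\}$. Let $G_k$ be the closure of the union of the lattice translates of the $k$-th iterate. We call $(G_k)$ a \emph{periodic discrete flow}, and write $\delta_k:=\dist(\cdot,G_k)$. By Lemma~\ref{lem:step}(a),
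\begin{equation}\label{balls}
\delta_{k-1}(x)\ge\varrho\ge C\sqrt h\quad\Longrightarrow\quad\delta_k(x)\ge\varrho-Ch/\varrho .
\end{equation}

On a hypersurface with unit normal $\nu$ we write $A=\nabla\nu$ and $H=\tr A$. The symbols $\nabla$ and $\Delta$ are intrinsic, and $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lemma}[Distance inequality]\label{lem:dist}
Let $k\ge1$, let $M\subset\R^{N+1}$ be a smooth hypersurface, and let $D=\delta_k|_M$ be positive and twice differentiable at $y$. Let $x\in G_k$ be a nearest point to $y$, and set $\bn=(y-x)/D$. Let $Q$ be a symmetric endomorphism of $T_yM$, and $S=I+Q$. Then, for every $\bar y\notin G_{k-1}$,
\begin{equation}\label{dist}
S^2:\big(\nabla^2D+(\bn\cdot\nu)A\big)-\frac{(|Q|+|\nabla D|^2)^2}{D}\le\frac{|\bar y-x|-\delta_{k-1}(\bar y)}h .
\end{equation}
\end{lemma}

\begin{proof}
The tangential part of $\bn$ is $\nabla D$. Let $\Pi$ be the orthogonal projection onto $\bn^\perp$. Let $O:\bn^\perp\to T_yM$ be the rotation through the angle between these two hyperplanes which fixes their intersection. Then $|\Pi O-I|=1-|\bn\cdot\nu|\le|\nabla D|^2$.

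For $x'$ near $x$ set $v=\Pi(x'-x)$, $v'=SOv$ and
\[
y'=\exp_yv'=y+v'-\tfrac12A(v',v')\nu+O(|v|^3).
\]
The function $D(y')-|y'-x'|$ is nonpositive for $x'\in G_k$. It equals
\[
\bn\cdot(x'-x)+\frac12\big(\nabla^2D+(\bn\cdot\nu)A\big)(v',v')-\frac{|\Pi v'-v|^2}{2D}+o(|x'-x|^2).
\]
Replace the remainder by $-\eps|x'-x|^2$, apply Lemma~\ref{lem:step}(c) to a translate whose closure contains $x$, and let $\eps\to0$. Since $|\Pi SO-I|\le|Q|+|\nabla D|^2$, the left side of \eqref{dist} is at most $-d_F(x)/h$, where $F\subset G_{k-1}$ is the predecessor of that translate. Finally, $-d_F(x)\le|\bar y-x|-d_F(\bar y)$ and $d_F(\bar y)\ge\delta_{k-1}(\bar y)$.
\end{proof}

The function $D$ is locally semiconcave where it is positive. So it is twice differentiable a.e., and the singular part of its Hessian is nonpositive. Since $S^2\ge0$, inequality \eqref{dist} also holds in the sense of distributions when $Q$ is a Lipschitz field.

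\subsection{Curvature estimates via noncollapsing}
Set $L:=|\log h|$ and $\tau:=hL^{14}$.

\begin{definition}\label{def:adm}
Let $C_0\ge1$ and $t_*\in[-1,-2\tau]$. A smooth mean curvature flow $M_t\subset\R^{N+1}$, $t\in[t_*,T+1]$, of periodic graphs over $\R^N$ is \emph{admissible} if, at time $t_*$:
\begin{itemize}
\item[i)] $|\nabla^jA|\le C_0$ for $0\le j\le3$, and the open balls of radius $1/C_0$ tangent to $M_{t_*}$, on either side, are disjoint from $M_{t_*}$;
\item[ii)] the period, the height and the slope are at most $h^{-C_0}$.
\end{itemize}
\end{definition}

Graphical flows exist for all times and preserve the bounds in ii) \cite{EH}. Until the end of Section~\ref{sec:avoid} we fix an admissible flow. Constants $C$ depend only on $n,C_0,T$, and $h$ is small in terms of these data. We let $\Omega_t$ be either the open epigraph or the open subgraph, and $\nu$ its outer normal. Points of $M_t$ are followed along the velocity $-H\nu$, and $\Box=\partial_t-\Delta$. Integrals on $M_t$ are taken over one period, whose area is at most $h^{-C}$.

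Let $R$ be the periodic solution of the linear problem
\begin{equation}\label{Req}
\Box R=-|A|^2R,\qquad R(\cdot,t_*)=R_0:=1/(4C_0).
\end{equation}

\begin{proposition}[Noncollapsing]\label{prop:nc}
The two open balls of radius $R(y,t)$ tangent to $M_t$ at $y$ are disjoint from $M_t$. In particular, $|A|^2\le N/R^2$.
\end{proposition}

\begin{proof}
Set $q(y,y')=2(y-y')\cdot\nu(y)/|y-y'|^2$ and $\mu_\pm(y)=\sup_{y'\ne y}\pm q(y,y')$. These functions are upper semicontinuous in $(y,t)$. They satisfy $\mu_\pm\ge\max\{0,\pm\kappa_i\}$, where $\kappa_i$ are the principal curvatures, with principal directions $e_i$. It suffices to prove that $\mu_++\mu_-\le1/R$.

We claim that near any $(y,t)$ there is a smooth function $q_+\le\mu_+$, equal to $\mu_+$ at $(y,t)$, and there are numbers $a_i$, such that at $(y,t)$
\begin{equation}\label{support}
\nabla_iq_+=-(q_+-\kappa_i)a_i,\qquad\Box q_+=|A|^2q_+-2\sum_i(q_+-\kappa_i)a_i^2 .
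\end{equation}
This is the computation of \cite{And,Bre}, with the diagonal treated as in \cite{ALM}. If $\mu_+(y,t)=0$, take $q_+=0$. Otherwise maximizing sequences are bounded, and there are two cases.

Suppose first that the supremum is attained at $y'\ne y$, and set $\mathbf c=y-y'$. The extremal ball touches $M_t$ at both points, so the reflection $O$ across $\mathbf c^\perp$ maps $T_yM_t$ onto $T_{y'}M_t$. Let the second point depend on the first through $\exp_{y'}\circ\,O\circ\exp_y^{-1}$, and let both follow the flow. Define $q_+=2v\cdot\nu$ with $v=\mathbf c/|\mathbf c|^2$, and $a_i=2v\cdot e_i$. At $(y,t)$ we have $\Box\mathbf c=0$ and $\nabla_i\mathbf c=a_i\mathbf c$. Hence $\nabla_iv=-a_iv$ and $\Box v=-2|a|^2v$. Together with $\nabla_i\nu=\kappa_ie_i$ and $\Box\nu=|A|^2\nu$, this gives \eqref{support}.

Suppose instead that $\mu_+=\kappa_1$ is the largest principal curvature. Along the geodesic $\gamma$ with unit initial velocity $e$,
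\[
q(y,\gamma(s))=A(e,e)+\tfrac s3\nabla A(e,e,e)+O(s^2).
\]
So the symmetric tensor $\nabla A$ vanishes on the top eigenspace, and we can write $\nabla_iA_{11}=-(\kappa_1-\kappa_i)a_i$ with $a_1=0$. Take a unit tangent field $X$ such that, at $(y,t)$, $X=e_1$, $\nabla_1X=-\sum_ia_ie_i$, and $\nabla_jX=0$ for $j>1$. Set $q_+=A(X,X)$. The evolution of $A$ and the Codazzi equations give
\[
\Box q_+=|A|^2q_++4\sum_ia_i\nabla_iA_{11}+2\sum_i(\kappa_1-\kappa_i)a_i^2 ,
\]
which is again \eqref{support}.

Reversing $\nu$ we obtain $q_-$, with coefficients $q_-+\kappa_i\ge0$ in \eqref{support}. For each $i$ the two coefficients add up to $\bar q:=q_++q_-$. By Cauchy--Schwarz, when $\bar q>0$,
\[
\Box\bar q\le|A|^2\bar q-2|\nabla\bar q|^2/\bar q .
\]
On the other hand, for $\eps>0$ the function $\Psi=e^{\eps(t-t_*)}/R$ satisfies $\Box\Psi=(\eps+|A|^2)\Psi-2|\nabla\Psi|^2/\Psi$, and $\Psi>\mu_++\mu_-$ initially. At a first point where $\mu_++\mu_-\ge\Psi$, the function $\bar q$ would touch $\Psi$ from below, which is impossible. Let $\eps\to0$.
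\end{proof}

Next we construct the functions which will absorb the quadratic errors.

\begin{lemma}[Potentials]\label{lem:pot}
One has $h^C\le R\le R_0$ and $|\nabla R|\le C_1L$ for a constant $C_1$. Set $\rho:=R/(C_1L)$, so that $|\nabla\rho|\le1$ and $\rho|A|\le C/L$. There are smooth periodic functions $\xi,\zeta,\cG_0,\cG$ with
\[
\cG_0\ge|A|^2+|\nabla\log R|^2,\qquad\cG=\cG_0+\sum_{j=1}^3\rho^{2j}|\nabla^jA|^2\le h^{-C},
\]
such that
\begin{align}
&0\le\xi\le CL,&&\Box\xi\ge\cG_0,&&|\nabla\xi|^2\le CL\,\cG_0,&&\rho|\nabla\xi|+\rho^2|\Box\xi|\le CL,\label{xi}\\
&|\zeta|\le CL,&&\Box\zeta\ge\cG,&&|\nabla\zeta|^2\le CL\,\cG .\label{zeta}
\end{align}
\end{lemma}

\begin{proof}
Let $\Box\omega=|A|^2$ with $\omega(\cdot,t_*)=0$. The function $f=|\nu_{N+1}|\le1$ satisfies $\Box\log f\ge|A|^2$. By the maximum principle and the slope bound, $0\le\omega\le\omega_*:=(C_0+1)L$. The function $\lambda:=\omega+\log(R/R_0)$ satisfies $\Box\lambda=|\nabla\log R|^2$. Hence $0\le\lambda\le\omega$, and $R\ge h^C$. Define
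\[
\xi:=3\omega-\omega^2/\omega_*+\lambda,\qquad\cG_0:=|A|^2+|\nabla\log R|^2+|\nabla\omega|^2/\omega_* .
\]
The first three properties in \eqref{xi} follow by differentiation.

For any function $g$ on the flow, Bochner's formula reads
\begin{equation}\label{bochner}
\Box|\nabla g|^2=-2|\nabla^2g|^2+2|A\nabla g|^2+2\nabla g\cdot\nabla\Box g .
\end{equation}
With \eqref{Req} this gives $\Box\sqrt{1+|\nabla R|^2}\le2R|A||\nabla A|\le|A|^2+R^2|\nabla A|^2$. Moreover,
\[
\Box(R^2|A|^2)\le-2R^2|\nabla A|^2+8R|\nabla R||A||\nabla A|\le-R^2|\nabla A|^2+16N|\nabla\log R|^2 ,
\]
by Proposition~\ref{prop:nc}. So $\sqrt{1+|\nabla R|^2}+R^2|A|^2-\omega-16N\lambda$ is a subsolution, and $|\nabla R|\le C_1L$.

Set $a_j=\rho^{2j}|\nabla^jA|^2$ and $b_j=\rho^2a_j$. Recall from \cite{Hui} that
\[
\Box|\nabla^jA|^2\le-2|\nabla^{j+1}A|^2+C|\nabla^jA|\sum_{i_1+i_2+i_3=j}|\nabla^{i_1}A||\nabla^{i_2}A||\nabla^{i_3}A| .
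\]
Since $\Box\rho\le0$, $|\nabla\rho|\le1$ and $\rho|A|\le C/L$, we get
\[
\Box b_0\le-a_1+Ca_0,\qquad\Box b_1\le-a_2+Ca_1,\qquad\Box b_2\le-a_3+Ca_2+CL^{-1}\sqrt{b_1a_1a_2}\,.
\]
Let $K$ be a large constant. Then $b_1+Kb_0-K^2\xi$ is a subsolution, so $b_1\le CL$, and $\Box b_2\le-a_3+C(a_1+a_2)$. Therefore, after enlarging $K$,
\[
\zeta:=K^3\xi-K^2b_0-Kb_1-b_2
\]
satisfies $\Box\zeta\ge\cG$. It follows that $\zeta\ge-C$, so $b_0,b_1,b_2\le CL$. Since $|\nabla b_j|^2\le Cb_j(a_j+a_{j+1})$, we obtain \eqref{zeta}. The same argument with the constant weight $\min\rho$ gives $|\nabla^3A|\le h^{-C}$.

Finally, \eqref{bochner} gives $\Box(\rho^2|\nabla\omega|^2)\le C(|\nabla\omega|^2+a_1)\le CL\,\Box\zeta$. Thus $\rho|\nabla\omega|\le CL$. This proves the last property in \eqref{xi} and the bound on $\cG$.
\end{proof}

\begin{lemma}[Local estimates]\label{lem:local}
Let $y\in M_t$ and $\rho_0=\rho(y,t)$.
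\begin{itemize}
\item[(a)] Every $y'\in M_t\cap B_{\rho_0/10}(y)$ is at intrinsic distance at most $2|y'-y|$ from $y$.
\item[(b)] If $|t'-t|\le\rho_0^2/C$ and $g$ is either $\log R$ or $\xi/L$, then $|g(y,t')-g(y,t)|\le C\sqrt{|t'-t|}/\rho_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On the intrinsic ball of radius $\rho_0/2$ we have $|A|\le C/(L\rho_0)$, so this ball is a graph of small slope. Its normal segments of length $\rho_0$ cover $B_{\rho_0/10}(y)$. By Proposition~\ref{prop:nc} they contain no other point of $M_t$.

(b) Both functions satisfy $|\nabla g|\le C/\rho$ and $|\Box g|\le C/\rho^2$. Assume that $\rho(y,\cdot)\in[\rho_0/2,2\rho_0]$ between $t$ and $t'$. At these times $\rho\ge\rho_0/4$ within intrinsic distance $\rho_0/4$ of $y$. The metric changes at rate at most $C|A|^2$, so the metrics are uniformly equivalent on the ball of radius $\rho_0/10$. Let $\bar g$ be the average of $g$ against a fixed cutoff function on the ball of radius $\varrho=\sqrt{|t'-t|}$ around $y$. Then $|\bar g-g(y,\cdot)|\le C\varrho/\rho_0$, and integrating $\Delta g$ by parts gives $|\bar g'|\le C/(\varrho\rho_0)$. This proves the estimate. For $g=\log R$ it improves the assumption, which is therefore removed by continuity.
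\end{proof}

\section{A discrete avoidance principle}\label{sec:avoid}

\subsection{The barrier}
We use the four lengths
\[
\ell=\sqrt h\,L^4,\qquad r_0=\sqrt h\,L^{10},\qquad R_1=\sqrt h\,L^{19},\qquad R_2=\sqrt h\,L^{22},
\]
and define on $M_t$
\begin{equation}\label{barrier}
r:=\frac{r_0R_2}{R+R_2}\,e^{-\xi/L^2},\qquad\hat r:=r+r_0\,\frac{R_1-R}{R_2},\qquad r^*:=\max\{r,\hat r\}.
\end{equation}
Thus $r^*=r\le hL^{32}/R$ where $R\ge R_1$, and $r^*=\hat r$ where $R\le R_1$. Write $t_k=kh$.

\begin{proposition}\label{prop:avoid}
Let $(G_k)$ be a periodic discrete flow with the same lattice as $M_t$, contained in $\{|x_{N+1}|\le h^{-C_0}\}$. Assume that $G_0\subset\Omega_0$, and that $\delta_0\ge2r^*$ on $M_0$. Then $G_k\subset\Omega_{t_k}$ whenever $t_k\le T$.
\end{proposition}

Once $G_k$ is empty there is nothing to prove. So we only consider nonempty iterates, for which $\delta_k\le h^{-C}$ on $M_t$. We prove by induction the statement
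\begin{equation}\label{Hk}
G_k\subset\Omega_{t_k}\qquad\text{and}\qquad\delta_k\ge(1-L^{-4})\,r^*\quad\text{on }M_{t_k}.\tag{$\mathrm H_k$}
\end{equation}

We first record some consequences of the definitions. Everywhere, $r\le r_0$, $r^*\le2r$, $|\nabla\log r^*|\le C/\rho$, and
\begin{equation}\label{logr}
\Box\log r\le\frac R{R+R_2}|A|^2-L^{-2}\cG_0 .
\end{equation}
On $\{R\le4R_1\}$ we have $r=r_0(1+O(1/L))$. On $\{R\ge R_1/10\}$ we have
\begin{equation}\label{scales}
r\le CL^{-8}\rho,\qquad h/\rho\le CL^{-28}r,\qquad\tau\le CL^{-22}\rho^2 .
\end{equation}
By Lemma~\ref{lem:local}(b), along the trajectory of a point of $\{R\ge R_1/10\}$,
\begin{equation}\label{slow}
\log R,\ \log r\text{ and }\log r^*\text{ vary by at most }CL^{-11}\text{ within time }2\tau .
\end{equation}

The next lemma advances one step at the price of a small loss. The two integral estimates which follow will recover this loss.

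\begin{lemma}[One-step estimate]\label{lem:crude}
Assume $(\mathrm H_{k-1})$. Then $G_k\subset\Omega_{t_k}$. Moreover, for $j\in\{k-1,k\}$ and $t\in[t_{k-1},t_k]$, on $M_t$,
\begin{equation}\label{crude}
\delta_j\ge(1-2L^{-4})r^*\ \text{ where }R\ge R_1/8,\qquad\delta_j\ge r_0/2\ \text{ where }R\le4R_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in M_{t_{k-1}}$ with $R(y)\ge R_1/10$. Set $\varrho=L^{-6}\rho(y)$ and $b=(1-\frac32L^{-4})r^*(y)$, so that $b\le CL^{-2}\varrho$. We claim that the ball
\[
B:=B_\varrho\big(y+(\varrho-b)\nu(y)\big)
\]
misses $G_{k-1}$. Let $x\in B\cap G_{k-1}$. Then $x\in\Omega_{t_{k-1}}$, whereas $x+b\nu(y)\notin\Omega_{t_{k-1}}$ by Proposition~\ref{prop:nc}. So there is $y'\in M_{t_{k-1}}$ with $\delta_{k-1}(y')\le b$ and $|y'-y|\le3\varrho$. By Lemma~\ref{lem:local}(a), $r^*(y')\ge(1-CL^{-6})r^*(y)$. This contradicts $(\mathrm H_{k-1})$.

By \eqref{balls}, $G_k$ misses the concentric ball $B'$ of radius $\varrho-Ch/\varrho$, and $h/\varrho\le CL^{-22}r$. During the step the point $y$ moves by at most $Ch/\rho$. With \eqref{scales} and \eqref{slow}, this proves the first inequality in \eqref{crude}, and also the second one where $R\ge R_1$.

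On the parabolic boundary of $\{R<R_1,\ t_{k-1}\le t\le t_k\}$ we now have $\delta_j\ge\frac45r_0$. At the initial time this follows from $(\mathrm H_{k-1})$ and \eqref{balls}. For each $x\in G_j$ the function $|y-x|^2+2N(t-t_{k-1})$ is annihilated by $\Box$ and tends to infinity with $|y|$. The minimum principle gives $\delta_j\ge r_0/2$ in this region.

In particular, $M_t$ does not meet $G_k$ during the step. So it remains to show that $G_k\subset\Omega_{t_{k-1}}$. Suppose that $x\in G_k\setminus\Omega_{t_{k-1}}$. By \eqref{balls}, $\delta_{k-1}(x)\le C\sqrt h$. If $y\in M_{t_{k-1}}$ is nearest to $x$, then $x=y+\theta\nu(y)$ with $0\le\theta\le C\sqrt h$, and $\delta_{k-1}(y)\le C\sqrt h$. By \eqref{crude}, $R(y)>4R_1$. But then $x$ lies in the ball $B'$ associated with $y$, a contradiction.
\end{proof}

\subsection{The unresolved region}
Let $\eta$ be an even mollifier on $\R^{N+1}$, supported in $B_\ell$, with $\int|D\eta|^2/\eta\le C\ell^{-2}$. For $t=t_{k-1}+\vartheta h$ with $\vartheta\in[0,1]$, set
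\[
\varphi_j=e^{-\delta_j/\ell},\qquad\psi_j=\eta*\varphi_j,\qquad\psi=(1-\vartheta)\psi_{k-1}+\vartheta\psi_k,\qquad W=e^{\hat r/\ell}.
\]
Let $\chi$ be a fixed smooth cutoff function of $R/R_1$, equal to $1$ for $R\le2R_1$ and supported in $\{R<4R_1\}$. Define
\[
J(t):=\int_{M_t}\chi W\psi .
\]
We call a quantity \emph{negligible} if it is at most $h^{-C}e^{-L^3/4}$.

\begin{lemma}\label{lem:rough}
Assume $(\mathrm H_{k-1})$. Then $J(t_k)\le J(t_{k-1})+e^{-L^2}$.
\end{lemma}

\begin{proof}
We work on $\{R<4R_1\}$.

\smallskip\noindent\textbf{Step 1:} \emph{The barrier.}
Here $R/R_2\le4L^{-3}$. By \eqref{logr}, \eqref{Req}, \eqref{xi} and $\Box r\le r\,\Box\log r$,
\begin{equation}\label{rhat}
\Box\hat r\le-\tfrac12L^{-2}r_0\,\cG_0,\qquad|\nabla\hat r|^2\le CL^{-3}r_0^2\,\cG_0 .
\end{equation}
Where $2R_1\le R\le4R_1$ we have $\hat r\le r-L^{-3}r_0$, and $\delta_j\ge r-2L^{-4}r_0$ by \eqref{crude}. Since $r_0/\ell=L^6$, there $W\psi_j\le e^{-L^3/2}$ for $j=k-1,k$. Consequently all terms below containing a derivative of $\chi$ are negligible.

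\smallskip\noindent\textbf{Step 2:} \emph{The discrete flow.}
For $|a|\le\ell$ let $D=\delta_k(\cdot+a)\ge r_0/3$. Apply Lemma~\ref{lem:dist} to the translated flow, with $Q=0$ and $\bar y=y$. Since $\partial_tD=-(\bn\cdot\nu)H$ a.e., we obtain, in the sense of distributions,
\[
\Box D\ge-\frac{(\delta_k-\delta_{k-1})(\cdot+a)}h-\frac{|\nabla D|^2}D .
\]
Hence, with all the $\varphi_j$ evaluated at $y+a$,
\[
\Box\varphi_k\le\frac{\varphi_k}h\log\frac{\varphi_{k-1}}{\varphi_k}-(1-3L^{-6})\frac{|\nabla\varphi_k|^2}{\varphi_k}.
\]
Average in $a$ and use Cauchy--Schwarz. This gives
\begin{equation}\label{psik}
\Box\psi_k\le\frac{\psi_{k-1}-\psi_k-\mathcal B}h-(1-3L^{-6})\frac{|\nabla\psi_k|^2}{\psi_k},\qquad
\mathcal B:=\eta*\Big(\varphi_{k-1}-\varphi_k-\varphi_k\log\frac{\varphi_{k-1}}{\varphi_k}\Big).
\end{equation}

Set $g=\psi-\psi_k=(1-\vartheta)(\psi_{k-1}-\psi_k)$. By \eqref{balls}, $\varphi_k\le(1+CL^{-14})\varphi_{k-1}$ at all the points involved. Therefore
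\[
\psi_k\le(1+CL^{-14})\psi,\qquad\mathcal B\ge\tfrac14\,\eta*\frac{(\varphi_{k-1}-\varphi_k)^2}{\varphi_{k-1}} .
\]
The function $\varphi_{k-1}$ varies by a bounded factor on balls of radius $\ell$, and $(1-\vartheta)\psi_{k-1}\le\psi$. Putting the derivative on $\eta$ and using Cauchy--Schwarz, we get for the full ambient gradient
\begin{equation}\label{Dg}
|Dg|^2\le C\ell^{-2}\mathcal B\,\psi .
\end{equation}

\smallskip\noindent\textbf{Step 3:} \emph{Integration.}
Let $X=\nabla\hat r/\ell$. Then
\[
\Box W=W\big(\Box\hat r/\ell-|X|^2\big),\qquad\Box g=\frac{\psi_k-\psi_{k-1}}h-H\partial_\nu g-\Delta g .
\]
Use the identity $\frac d{dt}\int f=\int(\Box f-H^2f)$ and \eqref{psik}, and integrate $\Delta g$ by parts. Up to negligible terms,
\begin{align*}
J'\le\int\chi W\Big\{\psi\,\frac{\Box\hat r}\ell
&-\Big[\psi|X|^2+2X\cdot\nabla\psi_k+(1-3L^{-6})\frac{|\nabla\psi_k|^2}{\psi_k}\Big]\\
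&-\Big[\frac{\mathcal B}h+H^2\psi+X\cdot\nabla g+H\partial_\nu g\Big]\Big\}.
\end{align*}
Completing the square, the first bracket is at least $|X|^2(\psi-(1+4L^{-6})\psi_k)\ge-CL^{-6}|X|^2\psi$. By \eqref{Dg} and $h/\ell^2=L^{-8}$,
\[
(|X|+|H|)|Dg|\le\mathcal B/h+CL^{-8}(|X|^2+H^2)\psi .
\]
So the second bracket is at least $-CL^{-8}|X|^2\psi$. Since $L^{-6}/\ell=1/r_0$, the expression in braces is at most $\ell^{-1}\psi\,(\Box\hat r+C|\nabla\hat r|^2/r_0)$. This is nonpositive by \eqref{rhat}.
\end{proof}

\subsection{The resolved region}
Here we compare values along trajectories, and we identify the slices $M_t$ through the flow. Let $D_k$ be the restriction of $\delta_k$ to $M_{t_k}$. Set $w:=\log r-L^{-6}\zeta$. By \eqref{logr} and Lemma~\ref{lem:pot},
\begin{equation}\label{w}
\Box w\le|A|^2-L^{-6}\cG,\qquad|\nabla w|^2\le C\cG .
\end{equation}
We average $w$ in time with the kernel $\beta_0(t)=\tau^{-2}(\tau-|t|)_+$, and define
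\[
w_k:=\int\beta_0(t-t_k)\,w(\cdot,t)\,dt,\qquad\Theta_k:=w_k-\log D_k,\qquad p:=L^6,\qquad I_k:=\int_{M_{t_k}}\chi_k\,e^{p\Theta_k}.
\]
Here $\chi_k$ is a fixed smooth cutoff function of $R(\cdot,t_k)/R_1$, equal to $1$ for $R\ge R_1/3$ and supported in $\{R>R_1/4\}$. By \eqref{slow} and \eqref{zeta},
\begin{equation}\label{wk}
|w_k-\log r(\cdot,t_k)|\le CL^{-5}\qquad\text{where }R(\cdot,t_k)\ge R_1/8 .
\end{equation}

\begin{lemma}\label{lem:smooth}
Assume $(\mathrm H_{k-1})$. Then $I_k\le I_{k-1}+e^{-L^2}$.
\end{lemma}

\begin{proof}
We work on $\{R(\cdot,t_k)>R_1/4\}$. Unless a time is indicated or integrated over, quantities and operators refer to $M_{t_k}$. Write $D=D_k\ge r/2$ and $v=\nabla\log D$. By \eqref{scales} and \eqref{slow}, for $|t-t_k|\le2\tau$ the function $\rho$ changes by a bounded factor, and the metric by a factor $1+O(L^{-22})$.

\smallskip\noindent\textbf{Step 1:} \emph{Time averages.}
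Let $\beta(t)=h^{-1}\int_0^h\beta_0(t+t'-t_k)\,dt'$, so that $w_k-w_{k-1}=h\int\beta\,\partial_tw\,dt$. From the explicit form of $\beta_0$ one has $(\beta_0(\cdot-t_k)-\beta)^2\le Ch\tau^{-2}\beta$. Hence
\begin{equation}\label{kernel}
\int_{\{\beta>0\}}\frac{(\beta_0(t-t_k)-\beta(t))^2}{\beta(t)}\,dt\le\frac{Ch}\tau=CL^{-14}.
\end{equation}
The kernel $\beta$ is unimodal, and it is at least half its maximum on $[t_{k-1},t_k]$. By Cauchy--Schwarz, every Lipschitz function $F$ of time satisfies
\begin{equation}\label{hardy}
\int\beta\,|F-F(t')|^2\,dt\le C\tau^2\int\beta\,|F'|^2\,dt\qquad\text{for }t'\in[t_{k-1},t_k].
\end{equation}
Set $\bar\cG=\int\beta\,\cG\,dt$. The evolution equations give $\big|\partial_t|A|\big|+\rho\big|\partial_t|\nabla A|\big|\le C\rho^{-2}\sqrt\cG$. So \eqref{hardy} and \eqref{scales} yield
\begin{equation}\label{pointwise}
\sup_{[t_{k-1},t_k]}\big(|A|^2+\rho^2|\nabla A|^2\big)\le C\bar\cG,\qquad\int\beta\,|A(t)|^2\,dt\le|A|^2+CL^{-22}\bar\cG .
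\end{equation}

For any function $f$ we have $\Delta_tf=\diver(\nabla^tf)+F(t)\cdot\nabla^tf$, where $\nabla^t$ is the gradient on $M_t$ and $F(t)=\nabla\int_t^{t_k}H^2$. Here $F(t_k)=0$ and $|F'|\le C\rho^{-2}\sqrt\cG$. Apply this with $f=w(\cdot,t)$, and integrate \eqref{w} against $\beta$. Using \eqref{kernel}--\eqref{pointwise} we obtain
\begin{equation}\label{wstep}
\frac{w_k-w_{k-1}}h\le\diver(\nabla w_k+Y_1)+|A|^2-\tfrac12L^{-6}\bar\cG,
\end{equation}
where $Y_1=\int\beta\,\nabla^tw\,dt-\nabla w_k$ satisfies $|Y_1|^2\le CL^{-14}\bar\cG$. Also $|\nabla w_k|^2\le C\bar\cG$.

\smallskip\noindent\textbf{Step 2:} \emph{The discrete flow.}
Set $\mathcal Q=|v|^2+\bar\cG$. We write $\mathcal E$ for any function, and $Y$ for any vector field, which is bounded by $h^{-C}$ and satisfies
\[
|\mathcal E|\le CL^{-7}\mathcal Q,\qquad|Y|^2\le CL^{-14}\mathcal Q\qquad\text{on }\{D\le2r\}.
\]
All the remainders below are bounded by $h^{-C}$, so we estimate them only on $\{D\le2r\}$. There $D/\rho\le CL^{-8}$ and $h/(\rho D)\le CL^{-28}$.

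Apply Lemma~\ref{lem:dist} with $Q=DA$, and with $\bar y$ the position of $y$ at time $t_{k-1}$. The nearest point $x$ belongs to $\Omega_{t_k}$, so it is not in $B_R(y+R\nu)$. Hence $\bn\cdot\nu\ge-D/(2R)\ge-\frac12$, and
\begin{equation}\label{tilt}
0\le1-\bn\cdot\nu\le2|\nabla D|^2=2D^2|v|^2 .
\end{equation}
We have $S^2:A=H+2D|A|^2+D^2\tr A^3$ and $S^2:\nabla^2D/D=S^2:\nabla v+|Sv|^2$. Moreover $|\nabla D|^4/D^2\le|v|^2$. So the left side of \eqref{dist}, divided by $D$, is at least
\[
S^2:\nabla v+(\bn\cdot\nu)\frac HD+|A|^2+\mathcal E .
\]

Let $\langle H\rangle$ be the mean of $H$ over $[t_{k-1},t_k]$. Since $\partial_t\nu=\nabla H$, \eqref{pointwise} gives
\[
\mathbf e:=\bar y-y=\int_{t_{k-1}}^{t_k}H\nu\,dt=h\langle H\rangle\nu+\mathbf e',\qquad|\mathbf e'|\le Ch^2\bar\cG/\rho,\qquad|\mathbf e|+|\mathbf e'|\le Ch/\rho\le D/2 .
\]
Thus $|\bar y-x|=|D\bn+\mathbf e|\le D+\bn\cdot\mathbf e+|\Pi\mathbf e|^2/D$, where $|\Pi\mathbf e|\le Ch|\nabla D|/\rho+|\mathbf e'|$. So the right side of \eqref{dist}, divided by $D$, is at most
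\[
\frac{D_k-D_{k-1}}{hD_k}+(\bn\cdot\nu)\frac{\langle H\rangle}D+\mathcal E .
\]
Using \eqref{tilt} and $1-D_{k-1}/D_k\le\log(D_k/D_{k-1})$, we conclude that
\begin{equation}\label{Dstep0}
\frac{\log D_k-\log D_{k-1}}h\ge S^2:\nabla v+|A|^2+\frac{H-\langle H\rangle}D+\mathcal E .
\end{equation}

Now $|S^2-I|\le CD|A|$ and $|\diver S^2|\le CD(|A||v|+|\nabla A|)$. Hence $S^2:\nabla v=\diver(v+Y)+\mathcal E$. The third term on the right of \eqref{Dstep0} is the linear truncation error. By the formula for $\Delta_t$ in Step 1 and by \eqref{pointwise},
\[
H-\langle H\rangle=\int_{t_{k-1}}^{t_k}\frac{t-t_{k-1}}h\big(\Delta_tH+|A|^2H\big)\,dt=h\diver Y_2+O(h\bar\cG/\rho),\qquad|Y_2|\le C\sqrt{\bar\cG}/\rho .
\]
Since $\frac hD\diver Y_2=\diver(\frac hDY_2)+\frac hDY_2\cdot v$, that term is of the form $\diver Y+\mathcal E$. Subtracting \eqref{Dstep0} from \eqref{wstep}, we arrive at
\begin{equation}\label{theta}
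\frac{\Theta_k-\Theta_{k-1}}h\le\diver(\nabla\Theta_k+Y)-\tfrac12L^{-6}\bar\cG+\mathcal E
\end{equation}
in the sense of distributions.

\smallskip\noindent\textbf{Step 3:} \emph{Integration.}
Let $j\in\{k-1,k\}$. Where $R_1/8\le R(\cdot,t_j)\le R_1/2$ we have $r^*\ge(1+\frac12L^{-3})r$. There $e^{p\Theta_j}\le e^{-L^3/4}$, by \eqref{crude} and \eqref{wk}. This covers the support of $\nabla\chi_k$ for $j=k$. By \eqref{slow}, it also covers the set $\{\chi_k>\chi_{k-1}\}$ for $j=k-1$. By \eqref{wk}, $e^{p\Theta_k}$ is negligible on $\{D>2r\}$ as well.

The area element decreases along the flow, and the exponential is convex. So, up to negligible terms, \eqref{theta} gives
\begin{align*}
\frac{I_k-I_{k-1}}{ph}&\le\int\chi_ke^{p\Theta_k}\frac{\Theta_k-\Theta_{k-1}}h\\
&\le\int_{\{D\le2r\}}\chi_ke^{p\Theta_k}\Big(-\frac p2|\nabla\Theta_k|^2+\frac p2|Y|^2-\frac12L^{-6}\bar\cG+\mathcal E\Big).
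\end{align*}
Finally $v=\nabla w_k-\nabla\Theta_k$, so that $p|Y|^2+|\mathcal E|\le CL^{-7}\mathcal Q\le CL^{-7}(|\nabla\Theta_k|^2+\bar\cG)$. The last integrand is therefore nonpositive.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
The assumption gives $(\mathrm H_0)$, and also $I_0+J(0)\le h^{-C}$. Suppose that $(\mathrm H_0),\dots,(\mathrm H_{k-1})$ hold. Lemma~\ref{lem:crude} gives $G_k\subset\Omega_{t_k}$. Lemmas~\ref{lem:rough} and~\ref{lem:smooth} give
\[
I_k+J(t_k)\le I_0+J(0)+2Th^{-1}e^{-L^2}\le h^{-C},
\]
with $C$ independent of $k$.

The function $p\Theta_k$ on $\{R\ge R_1/2\}$, and the function $(\hat r-\delta_k)/\ell$ on $\{R\le2R_1\}$, have gradients bounded by $h^{-C}$. The respective cutoffs equal $1$ on these sets, and $W\psi_k\ge e^{-1}e^{(\hat r-\delta_k)/\ell}$. Intrinsic balls of radius $\varrho\le\frac12\min\rho$ have area at least $\varrho^N/C$. Integrating over balls whose radius is a large power of $h$, we find
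\[
p\,\Theta_k\le CL\quad\text{where }R\ge R_1,\qquad\hat r-\delta_k\le CL\ell\quad\text{where }R\le R_1 .
\]
Recall \eqref{wk} and $p=r_0/\ell=L^6$. In both regions we obtain $\delta_k\ge(1-CL^{-5})r^*$, which implies \eqref{Hk}.
\end{proof}

\section{The error estimate and consequences}\label{sec:main}

To apply Proposition~\ref{prop:avoid}, we lift discrete flows from $\R^N$ to bounded discrete flows in $\R^{N+1}$. The next lemma shows that a truncation at polynomial distance is not felt near the origin. Set $Z:=h^{-5}$.

\begin{lemma}[Truncated cylinders]\label{lem:lift}
Let $(F_k)$ be a discrete flow in $\R^N$ with step $h'\in\{h,h/2\}$, starting from a smooth bounded open set. Let either $\mathcal C_k=F_k\times\R$ for all $k$, or $\mathcal C_k=(\R^N\setminus\overline{F_k})\times\R$ for all $k$. Let $(U_k)$ be a discrete flow in $\R^{N+1}$ with step $h'$ and $U_0=(\mathcal C_0+B_h)\cap B_Z$. If $h$ is small in terms of $n$ and $T$, then $\mathcal C_k\cap B_{Z/2}\subset U_k$ for $kh'\le T$.
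\end{lemma}

\begin{proof}
Set $\gamma=h^3$, $\gamma_k=h-3k\gamma>0$ and $Z_k=Z-k(h^{-3}+3)\ge Z/2$. We show by induction that
\[
(\mathcal C_k+B_{\gamma_k})\cap B_{Z_k}\subset U_k .
\]
If $F_{k-1}$ is empty, the inductive step is either trivial or follows from Lemma~\ref{lem:step}(a). Otherwise, by slicing, $\mathcal C_k$ minimizes $P+\frac1{h'}\int d_{\mathcal C_{k-1}}$ under compactly supported perturbations.

Fix $a$ with $|a|\le\gamma_{k-1}-\gamma$. For $\varrho\le Z_{k-1}-2$ set $V_\varrho=((\mathcal C_k+a)\setminus U_k)\cap B_\varrho$. Let $x\in V_\varrho$. Lemma~\ref{lem:step}(a) gives $d_{\mathcal C_{k-1}+a}(x)\le C\sqrt h$ and $d_{U_{k-1}}(x)\ge-C\sqrt h$. By the inductive hypothesis, $U_{k-1}$ contains $(\mathcal C_{k-1}+a+B_\gamma)\cap B_2(x)$. Hence
\[
d_{U_{k-1}}\le d_{\mathcal C_{k-1}+a}-\gamma\qquad\text{on }V_\varrho .
\]
Compare $\mathcal C_k+a$ with $(\mathcal C_k+a)\setminus V_\varrho$, and $U_k$ with $U_k\cup V_\varrho$. Adding the two inequalities and using the submodularity of the perimeter, we get for a.e.\ $\varrho$
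\[
\frac\gamma{h'}|V_\varrho|\le2\frac d{d\varrho}|V_\varrho| .
\]
It follows that $|V_{Z_k+1}|\le e^{-1/(2h)}|B_Z|$.

Suppose that $x=x'+a_0\in B_{Z_k}\setminus U_k$, with $x'\in\mathcal C_k$ and $|a_0|<\gamma_k$. Integrate the last bound over $a\in B_{2\gamma}(a_0)$. By Fubini's theorem and Lemma~\ref{lem:step}(b),
\[
e^{-1/(2h)}|B_Z||B_{2\gamma}|\ge|B_\gamma(x)\setminus U_k|\;|\mathcal C_k\cap B_\gamma(x')|\ge\gamma^{2N+2}/C .
\]
This is impossible for small $h$.
\end{proof}

We can now compare two step sizes by placing a graph between the lifted flows.

\begin{proposition}\label{prop:two}
Let $h$ be small in terms of $E_0$ and $s_0$, let $\eps(h):=h|\log h|^{33}$, and let $|s|\le2s_0$. Let $F_t$ and $F'_t$ be discrete flows starting from $E_0(s)$ and $E_0(s+\eps(h))$ respectively, each with step $h$ or $h/2$. Then $F_t\subset F'_t$ for all $t\in h\mathbb N$.
\end{proposition}

\begin{proof}
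It suffices to consider $t\le T$. Set $\sigma=d_{E_0}-s-\eps(h)/2$. In the $(\sigma,z)$-plane take the graph of $\max\{-2Z,\min\{Z\sigma/h,2Z\}\}$. Round off its two corners within distance $s_0$, without increasing the slope. This can be done so that the resulting smooth graph $\Gamma$ has curvature, derivatives of curvature and radii of tangent discs controlled in terms of $s_0$ alone. The hypersurface
\[
\{(x,z)\in\R^N\times\R:(\sigma(x),z)\in\Gamma\}
\]
is a smooth graph over $\R^N$, and it is horizontal outside $\{|\sigma|\le2s_0\}$. We extend it from the cube $[-2Z,2Z]^N$ periodically. Let $M_t$ be its mean curvature flow, started at $t_*=-h|\log h|^{15}$. This flow is admissible for both step sizes, with $C_0$ depending only on $E_0$ and $s_0$. Since $|t_*|$ is small, $|A|\le2C_0$ on $[t_*,0]$. So on $M_0$ we have $R\ge R_0/2$ and $r^*\le Ch|\log h|^{32}$.

Apply Lemma~\ref{lem:lift} to the cylinders over $F_t$, and to the cylinders over $\R^N\setminus\overline{F'_t}$. We obtain discrete flows $U_t$ and $U'_t$, which stay in $B_Z$ by \eqref{radius}. In the slab $\{|z|\le Z\}$ the curve $\Gamma$ satisfies $|\sigma|\le h$, and $M_t$ moves by at most $C|t_*|$ before time $0$. Hence $U_0$ and $U'_0$ lie on opposite sides of $M_0$, at distance at least $\eps(h)/4\ge2r^*$ from it.

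Proposition~\ref{prop:avoid}, applied to the periodic extension of each flow, shows that $U_t$ and $U'_t$ lie on opposite sides of $M_t$ for $t\in h\mathbb N$, $t\le T$. In particular they are disjoint. Since $F_t$ is contained in the ball of radius $Z/2$, Lemma~\ref{lem:lift} gives $F_t\subset\overline{F'_t}$. By Lemma~\ref{lem:step}(b), $F_t$ is open and $F'_t$ is the interior of its closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h_j=2^{-j}h$ and $s_j^\pm=s\pm\sum_{i<j}\eps(h_i)$. For small $h$ we have $|s_j^\pm-s|\le3\eps(h)\le s_0$. For $j\ge1$ choose discrete flows $F^{j,\pm}_t$ with step $h_j$ from $E_0(s^\pm_j)$. Repeated use of Proposition~\ref{prop:two} gives $F^{j,-}_t\subset E^h_t\subset F^{j,+}_t$ for all $j$ and all $t\in h\mathbb N$. Let $j\to\infty$. By Theorem~\ref{thm:qual},
\[
\{u(\cdot,t)<s-3\eps(h)\}\subset E^h_t\subset\{u(\cdot,t)\le s+3\eps(h)\}\qquad\text{for }t\in h\mathbb N .
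\]
Let $\phi$ be smooth and nondecreasing, equal to the identity on $[-3s_0,3s_0]$ and locally constant outside $[-4s_0,4s_0]$. Then $\phi(u)$ solves the level set equation with smooth initial datum, so it is Lipschitz in time \cite{ES1}. The inclusions therefore hold for all $t$, with $3\eps(h)+Ch\le\eps_h$ in place of $3\eps(h)$.
\end{proof}

\begin{remark}[A logarithm is necessary]\label{rmk:ball}
Let $E_0=B_1$, so that $u=\sqrt{|x|^2+2nt}-1$ where $u<1$. Let $k$ be the largest integer with $1-2nkh\ge\sqrt h$. By \eqref{radius}, either $E^h_k$ is empty or
\[
\varrho_k^2\le1-2nkh-\sum_{j=1}^k\frac{n^2h^2}{1-2njh}\le1-2nkh-\frac n5\,h|\log h|
\]
for small $h$. In both cases $E^h_k$ misses a point where $u(\cdot,kh)\le-\frac n{10}h|\log h|$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
By \eqref{main}, $E^h_t\triangle E_t\subset\{|u(\cdot,t)-s|\le\eps_h\}$. This gives the first estimate in \eqref{rates}.

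Let $h_j=2^{-j}h$, and for $j\ge1$ choose discrete flows $E^{h_j}_t$ from $E_0(s)$. For $t\ge h_j$ we can apply Lemma~\ref{lem:step}(d) to each of $E^{h_j}_t$ and $E^{h_{j+1}}_t$, with the other as competitor. For $t<h_j$ both perimeters are at most $P(E_0(s))$. Hence
\[
\int_0^\infty\big|P(E^{h_j}_t)-P(E^{h_{j+1}}_t)\big|\,dt\le Ch_j^{-1/2}\eps_{h_j}^\alpha .
\]
Since $\alpha>\frac12$, the functions $t\mapsto P(E^{h_j}_t)$ converge in $L^1$, and their limit is within $Ch^{-1/2}\eps_h^\alpha$ of $t\mapsto P(E^h_t)$. By lower semicontinuity the limit is at least $P(E_t)$ for a.e.\ $t$. By Lemma~\ref{lem:step}(d) with $G=E_t$ and the first estimate, it is also at most $P(E_t)$ for a.e.\ $t$. This proves \eqref{rates}.

The quantity $\mathfrak m(s,\eps)$ is the measure of $[s-\eps,s+\eps]$ for the push-forward of $dx\,dt$ under $u$. This measure is finite on $[-2s_0,2s_0]$. For each $\alpha\in(0,1]$, its upper $\alpha$-dimensional density is therefore finite outside an $\HH^\alpha$-null set. This gives (i) and (ii).

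In case (iii), the flow of $\partial E_0(\eps)$ is smooth for a uniform time and moves inward with speed bounded below. So $\{u(\cdot,C\eps)\le\eps\}\subset\{u(\cdot,0)<-\eps\}$ for small $\eps$. By comparison, $\{u(\cdot,t+C\eps)\le\eps\}\subset\{u(\cdot,t)<-\eps\}$ for all $t$. Integrating in time, we conclude that
\[
\mathfrak m(0,\eps)\le\int_0^{C\eps}|\{u(\cdot,t)\le\eps\}|\,dt\le C\eps .\qedhere
\]
\end{proof}

\end{document}
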